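# Thick wandering characters of free groups are primitive stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minsky asked whether the primitive stable characters form the largest domain of discontinuity for $\mathrm{Out}(F_n)$ in the $\mathrm{PSL}_2(\mathbb C)$-character variety of $F_n$. We prove this in every rank $n\ge3$ among characters satisfying a thickness condition, without assuming discreteness. Thickness holds, for instance, when the elements of proper free factors are not arbitrarily short. It follows, with no thickness assumption, that no domain of discontinuity meets the boundary of the primitive stable locus. The proof constructs a set of finite volume that is visited infinitely often by almost every thick character that is Schottky on proper free factors but not primitive stable. In rank two, we show that primitive stability is maximal up to a null set for actions on $\mathbb H^d$, for every $d$.

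## 1. Introduction

Let $F=F_n$ be the free group of rank $n$, and let $G$ be $\mathrm{PSL}_2(\mathbb C)$ or $\mathrm{Isom}(\mathbb H^d)$. The group $\mathrm{Out}(F_n)$ acts on the character variety $\chi(F_n,G)$. A *domain of discontinuity* is an invariant open set on which this action is properly discontinuous. The question behind Fléchelles' paper [Flé25], and behind much of the work it builds on, is how large such a domain can be.

### 1.1. Primitive stability and the $Q$-conditions

An element of $F$ is *primitive* if it belongs to a basis, and *separable* if it lies in a proper free factor. Given a representation $\rho$, we write $\ell(g)$ for the translation length of $\rho(g)$.

A representation is *primitive stable* if an orbit map sends the axes of all primitive elements in the Cayley tree to uniform quasi-geodesics. Minsky [Min13] proved that such characters form a domain of discontinuity, which for $G=\mathrm{PSL}_2(\mathbb C)$ contains characters with dense image. He asked whether this domain is the largest one; see also [Lub11].

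Following [Bow98, TWZ08, Flé25], we say that $\rho$ satisfies the *$Q_L$-conditions* if all primitive elements are loxodromic and only finitely many conjugacy classes of them have $\ell\le L$. It satisfies the *strong $Q$-conditions* if this holds for every $L$. Primitive stability implies the strong $Q$-conditions.

### 1.2. Wandering characters

A character is *wandering* if it has a neighborhood $V$ such that $\phi V\cap V\ne\varnothing$ for only finitely many $\phi\in\mathrm{Out}(F)$. It is *recurrent* if it is the limit of its images under a sequence of distinct outer automorphisms.

Every point of a domain of discontinuity is wandering, and wandering points are not recurrent. Minsky's question would therefore be settled by showing that wandering characters are primitive stable.

### 1.3. Known results

In rank two, the $Q$-conditions were shown to be equivalent to primitive stability:

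- by Lee–Xu [LX20] and Series [Ser19] in $\mathbb H^3$;
- by Fléchelles [Flé25] in $\mathbb H^d$, under the half-length property;
- by Schlich [Sch22, Sch25] in Gromov hyperbolic spaces.

These results compare sufficient conditions for proper discontinuity, and do not give a necessary one.

In the other direction, Gelander and Minsky [GM13] proved that, for $n\ge3$, the action is ergodic on the representations into $\mathrm{SL}_2(\mathbb C)$ that have dense image on some proper free factor. This says nothing about a representation that is Schottky on every proper free factor without being primitive stable. For closed surface groups, quasi-Fuchsian space is known to be a maximal connected domain of discontinuity [SS06, CS13].

### 1.4. Results

Except in Theorem 1.6, Section 2.3 and Section 6, we take $G=\mathrm{PSL}_2(\mathbb C)$ and $n\ge3$. For a loxodromic element $\rho(g)$, let $\lambda(g)=\ell(g)+i\theta(g)$ be its complex length, with $\theta(g)\in(-\pi,\pi]$.

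**Definition 1.1.** Let $0<\eta\le1$. A representation is *$\eta$-thick* if all nontrivial separable elements are loxodromic and

1. $\ell(w)\ge\eta$ for every primitive $w$;
2. $|\lambda(g)|^2\ge\eta\,\ell(g)$ for every nontrivial separable $g$.

It is *thick* if it is $\eta$-thick for some $\eta$.

The first condition says that the primitive systole of [Flé25] is positive. The second allows arbitrarily short separable elements. It only forbids their complex lengths from tending to $0$ horocyclically in the right half-plane.

**Theorem 1.2.** *Let $n\ge3$ and $\rho:F_n\to\mathrm{PSL}_2(\mathbb C)$. The following are equivalent:*

1. *$\rho$ is primitive stable;*
2. *$[\rho]$ is wandering, and $\inf\ell(g)>0$ over the nontrivial separable $g$;*
3. *$[\rho]$ is wandering and $\rho$ is thick.*

In other words, the primitive stable locus is the largest domain of discontinuity consisting of thick characters. The two corollaries below involve no thickness assumption.

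**Corollary 1.3.** *No boundary point of the primitive stable locus is wandering. Hence this locus is a union of connected components of any domain of discontinuity containing it.*

**Corollary 1.4.** *Suppose that $\rho(F_n)$ lies in a geometrically finite Kleinian group, for instance a lattice. Then $[\rho]$ lies in some domain of discontinuity if and only if $\rho$ is primitive stable.*

Theorem 1.2 is deduced from a measurable dichotomy. Null sets refer to Haar measure on $G^n$.

**Theorem 1.5.** *Let $n\ge3$. Almost every thick representation that is Schottky on all proper free factors is either primitive stable or recurrent.*

In the setting of [Flé25], the dichotomy holds with no hypothesis at all.

**Theorem 1.6.** *Let $d\ge2$. Almost every representation $F_2\to\mathrm{Isom}(\mathbb H^d)$ is either primitive stable or recurrent. Hence every domain of discontinuity in $\chi(F_2,\mathrm{Isom}(\mathbb H^d))$ is contained in the primitive stable locus up to a null set.*

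**Remark 1.7.** We do not prove that wandering characters are always thick, so Minsky's question is not completely answered here. Theorem 1.2 and Lemma 2.1 show what a counterexample must look like. It would be an open set, disjoint from the closure of the primitive stable locus, carrying a single sequence of elements that violates condition 1 or 2 of Definition 1.1 at all of its points.

The proof starts from a short primitive element and rebuilds $F$ from it in boundedly many steps. Each step joins convex hulls of free factors by a segment of bounded length. The resulting basis can be arbitrarily long, because the convex cores can be large. However, the *boundaries* of these cores have bounded diameter, so each step costs only a bounded factor in volume. All the bases obtained in this way therefore lie in one set of finite volume, which almost every non-recurrent orbit visits finitely often.

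Chains of free factors with nearby hulls come from Kapovich and Weidmann [KW04], and from the minimal carrier graphs of White [Whi02], Souto [Sou08] and Biringer–Souto [BS17]. We prove the version we need, which also keeps a given primitive axis quasi-geodesic. Normal families of traces and the invariant volume were used in a related setting by Rebelo and Roeder [RR21]. The main new point is that the set of all chains has finite volume.

Section 2 contains preliminaries, and Section 3 constructs the chains. Section 4 deduces primitive stability from the strong $Q$-conditions. Section 5 proves the volume bound and the main theorems. Section 6 treats rank two, and Section 7 lists open questions.

## 2. Free factors and thick representations

We often write $g$ for $\rho(g)$. *Schottky* means faithful and convex cocompact; for a cyclic group it means loxodromic. We use the Morse lemma, the local-to-global principle for quasi-geodesics, and the standard properties of projections to quasiconvex sets [CDP90].

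### 2.1. Wandering characters

**Lemma 2.1.** *If $[\rho]$ is wandering, then $\rho$ has a neighborhood $U$ in $\mathrm{Hom}(F,G)$ with the following properties.*

1. *Every point of $U$ is non-recurrent, and is Schottky on every proper free factor.*
2. *For any two points of $U$, the functions $\ell(g)$ and $|\lambda(g)|^2/\ell(g)$ agree up to a multiplicative constant independent of the nontrivial separable element $g$.*

*In particular, thickness holds at every point of $U$ or at none, and the same is true of the strong $Q$-conditions.*

*Proof.* Let $V$ be as in the definition of wandering. Let $U$ be a ball around $\rho$, in a holomorphic chart, that projects into $V$. Its points are not recurrent.

Suppose that $\rho'\in U$ is not discrete and faithful on a proper free factor $A$. Then there are distinct $g_j\in A$ with $\rho'(g_j)\to1$. Extend a basis of $A$ to a basis of $F$, and let $t$ be one of the new elements. The automorphisms $\phi_j$ that send $t$ to $tg_j$ and fix the rest of the basis are distinct in $\mathrm{Out}(F)$. Since $\rho'\circ\phi_j\to\rho'$, this contradicts the choice of $V$.

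So the restrictions of $U$ to $A$ form an open set of discrete faithful representations. By Sullivan's theorem [Sul85], the interior of the set of discrete faithful representations of a free group is the set of Schottky representations. For a cyclic group this is elementary. This proves (1).

For a nontrivial separable $g$, the complex length now has a holomorphic branch $\lambda_g$ on $U$ with positive real part. The functions
$$\operatorname{Re}\lambda_g\qquad\text{and}\qquad \operatorname{Re}\frac1{\lambda_g+2\pi ip}=\frac{\operatorname{Re}\lambda_g}{|\lambda_g+2\pi ip|^2}\quad(p\in\mathbb Z)$$
are positive and harmonic. Harnack's inequality gives (2). ∎

**Lemma 2.2.** *If $\rho$ is primitive stable, then $\inf\ell(g)>0$ over the nontrivial separable $g$.*

*Proof.* Let $\|\cdot\|$ denote cyclically reduced length. There is $\kappa>0$ such that $\ell(w)\ge\kappa\|w\|$ for every primitive $w$. Write $F=A*\langle t\rangle$ with $g\in A$. The elements $tg^m$ are primitive.

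Since $tg^+\ne g^-$ in $\partial F$, we have $\|tg^m\|=m\|g\|+O(1)$. On the other hand, $\ell(tg^m)\le d(o,g^mo)+O(1)$ for a fixed point $o$. Dividing by $m$ and letting $m\to\infty$ gives $\ell(g)\ge\kappa\|g\|\ge\kappa$. ∎

### 2.2. Convex hulls

Let $\mathcal T_\eta$ be the set of $\eta$-thick representations that are Schottky on every proper free factor. For a nontrivial proper free factor $A$, let $\Lambda(A)$ be its limit set and $H(A)\subset\mathbb H^3$ the convex hull of $\Lambda(A)$.

**Lemma 2.3.** *There is $c=c(\eta)\ge1$ with the following property. If $\rho\in\mathcal T_\eta$, and $d(x,gx)<1$ for some $g\in A\smallsetminus\{1\}$, then $d(x,H(A))\le c$.*

*Proof.* Let $r$ be the distance from $x$ to the axis of $g$, and write $\lambda(g)=\ell+i\theta$. We may assume $r\ge1$. We have
$$\cosh d(x,gx)-1=(\cosh\ell-1)\cosh^2r+(1-\cos\theta)\sinh^2r.\tag{2.1}$$
If $A$ is cyclic, then $\ell\ge\eta$, and (2.1) bounds $r$.

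Otherwise, consider the cylinder of radius $r$ around the axis. Its quotient by $\langle g\rangle$ is a flat torus, whose lattice is generated by $(0,2\pi\sinh r)$ and $(\ell\cosh r,\theta\sinh r)$. Its area is at most $2\pi\ell\cosh^2r$.

Apply thickness to the powers of $g$, and note that $\ell<1$. This shows that every nonzero lattice vector has length at least $\sqrt{\eta\ell}\,\sinh r$. Hence the diameter of the torus is at most a constant, depending only on $\eta$, times its systole. By (2.1), the systole is bounded by a universal constant.

Finally, $\Lambda(A)$ contains a point not fixed by $g$. The perpendicular from the axis to this point lies in $H(A)$ and crosses the cylinder. So do its translates by $\langle g\rangle$, and one of them passes boundedly close to $x$. ∎

Let $C(A)$ be the closed $c$-neighborhood of $H(A)$. It is convex, $A$ acts on it properly and cocompactly, and $C(A)\subset C(A')$ when $A\subset A'$. Its boundary is homeomorphic to $\Omega(A)=\partial\mathbb H^3\smallsetminus\Lambda(A)$, so it is connected.

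By Lemma 2.3, every nontrivial element of $A$ moves every point of $\partial C(A)$ by at least $1$. Normal rays to a convex set diverge. Hence there is a universal constant $c_0$ such that
$$d(x,gx)\ge2\,d(x,C(A))-c_0\qquad\text{for all }x\in\mathbb H^3,\ g\in A\smallsetminus\{1\}.\tag{2.2}$$

### 2.3. The invariant measure

In this paragraph $G$ may also be $\mathrm{Isom}(\mathbb H^d)$. Let $m_G$ be its Haar measure, which is bi-invariant.

For $r\ge2$, consider the tuples in $G^r$ with trivial centralizer and no common fixed point at infinity. They form an open set of full measure, on which $G$ acts freely and properly by conjugation. Let $X_r$ be the quotient.

Given a Borel section $s$ over $X_r$, the map $(\alpha,g)\mapsto g\,s(\alpha)g^{-1}$ identifies $m_G^{\otimes r}$ with a product $\nu_r\otimes m_G$. The measure $\nu_r$ does not depend on $s$. It is $\mathrm{Out}(F_r)$-invariant, because Nielsen moves preserve $m_G^{\otimes r}$.

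The following properties are direct consequences of the definition.

- **(M1)** The injection $(\alpha,t)\mapsto[s(\alpha),t]$ identifies $\nu_r\otimes m_G$ with the restriction of $\nu_{r+1}$ to its image.
- **(M2)** The injection $(\alpha,\beta,g)\mapsto[s(\alpha),g\,s(\beta)g^{-1}]$ identifies $\nu_r\otimes\nu_{r'}\otimes m_G$ with the restriction of $\nu_{r+r'}$ to its image.
- **(M3)** If $\mathcal K\subset G$ is compact, the points of $X_2$ represented in $\mathcal K^2$ form a set of finite measure.

For (M3), conjugate $\mathcal K^2$ by a compact neighborhood $\mathcal K_0$ of the identity. The result is compact, and it meets each relevant $G$-orbit in a set of measure at least $m_G(\mathcal K_0)$.

**Lemma 2.4.** *Let $B\subset X_n$ have finite measure. For almost every non-recurrent $\alpha\in X_n$, only finitely many $\phi\in\mathrm{Out}(F_n)$ satisfy $\phi\alpha\in B$.*

*Proof.* Let $V$ belong to a countable base of open sets, and let $M\in\mathbb N$. Let $Z$ be the set of $\alpha\in V$ such that at most $M$ elements $\phi$ satisfy $\phi\alpha\in V$. These countably many sets $Z$ cover the non-recurrent points.

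Any point is sent into $Z$ by at most $M$ elements. Hence
$$\sum_\phi\nu_n(Z\cap\phi^{-1}B)=\int_B\#\{\phi:\phi^{-1}\beta\in Z\}\,d\nu_n(\beta)\le M\,\nu_n(B).$$
The Borel–Cantelli lemma concludes the proof. ∎

## 3. Straightening primitive elements

### 3.1. Trees and realizations

A *system* $\mathcal A$ is the set of conjugacy classes of nontrivial proper free factors $A_1,\dots,A_m$, with $m\ge0$, such that $F=A_1*\dots*A_m*F'$ for some possibly trivial $F'$.

An *$\mathcal A$-tree* is a minimal simplicial $F$-tree without inversions such that:

- edge stabilizers are trivial;
- the nontrivial vertex stabilizers are exactly the conjugates of the $A_i$;
- every vertex with trivial stabilizer has valence at least $3$.

Such a tree has at most $3n$ orbits of edges. We call a vertex *trivial* or *nontrivial* according to its stabilizer.

Fix $\rho\in\mathcal T_\eta$. A *realization* of an $\mathcal A$-tree assigns equivariantly a point $f(h)\in\mathbb H^3$ to each half-edge $h$, subject to two rules. All half-edges at a trivial vertex are sent to the same point. Half-edges at a vertex with stabilizer $A\ne1$ are sent into $C(A)$.

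Each edge is thus realized by a geodesic segment. The *length* of the realization is the sum of the lengths of these segments over the orbits of edges.

**Definition 3.1.** Let $w$ be primitive and act hyperbolically on the tree. List the half-edges along its axis, in order, as $(h_i)_{i\in\mathbb Z}$. Let $t_i$ be the coordinate of the projection of $f(h_i)$ to the oriented axis of $\rho(w)$. We say that $w$ is *$K$-straight* if every $f(h_i)$ lies within $K$ of that axis, and
$$t_j-t_i\ge\frac{j-i}K-K\qquad\text{for all } i\le j.$$
If $w$ fixes a vertex, we declare it $K$-straight for every $K$.

The displayed inequality is inherited by subsequences of $(h_i)$.

### 3.2. Finding a short subgraph

**Proposition 3.2.** *For every $K$ there are $K'$ and $D$, depending only on $n,\eta,K$, with the following property. Let $\rho\in\mathcal T_\eta$ be non-Schottky, and let $w$ be $K$-straight in a realization of an $\mathcal A$-tree.*

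*Then $w$ is $K'$-straight in a realization of an $\mathcal A$-tree whose quotient graph has a subgraph of length at most $D$ of one of two kinds: an embedded loop, or an arc joining two distinct nontrivial vertices.*

*Proof.* Let $K'=\max(K,K_0)$, where $K_0=K_0(n)$ is defined in Step 2. Among all realizations of $\mathcal A$-trees in which $w$ is $K'$-straight, choose one whose length is within $1$ of the infimum.

If no $D$ works, we obtain a sequence of such data, indexed by $k$, in which the $k$-th quotient graph has no subgraph of the required kind of length at most $k$. Pass to a subsequence along which the quotient graph is constant, and each edge is either *short* (of bounded length) or *long* (of length tending to infinity). We omit the index $k$, and write $O(1)$ for quantities bounded along the subsequence.

Each component of the short subgraph is a tree with at most one nontrivial vertex. In particular, there is a long edge. Remove the interiors of the long edges from the $\mathcal A$-tree, and call the remaining components *clusters*.

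Let $A_Y$ be the stabilizer of a cluster $Y$. If $A_Y\ne1$, put $C_Y=C(A_Y)$. Otherwise let $C_Y$ be the image of one vertex of $Y$, chosen equivariantly. For every half-edge $h$ at a vertex of $Y$, we have $d(f(h),C_Y)=O(1)$.

Choose $R\to\infty$, at most one third of the length of each long edge. For a half-edge $h$ of a long edge, let $p(h)$ be the point of that edge at distance $R$ from $f(h)$.

*Step 1: rebuilding a cluster.* Let $h_1,\dots,h_m$ represent the $A_Y$-orbits of long half-edges at $Y$, so that $m\le6n$. Put $Z_0=C_Y$. Inductively, let $\sigma_j$ be a shortest segment from $p(h_j)$ to $Z_{j-1}$, let $q_j\in Z_{j-1}$ be its foot, and put $Z_j=Z_{j-1}\cup A_Y\sigma_j$.

We make the same construction abstractly. Starting from $C_Y$, we glue a copy of each $a\sigma_j$ by its foot only, equivariantly. This gives a space $Y'$, consisting of $C_Y$ with finite trees attached, which maps onto $Z_m$. Let $d'$ be its path metric. We claim that
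$$d'(x,x')\le d(x,x')+c_1\qquad\text{for all }x,x'\in Y',\tag{3.1}$$
where $c_1$ depends only on $n$.

We argue by induction on $j$. If the claim holds before $\sigma_j$ is attached, then $Z_{j-1}$ is uniformly quasiconvex. Thus there is a uniform constant $\kappa$ with the following two properties, in which $q,q'$ are nearest points of $Z_{j-1}$ to $x,x'$:
$$d(x,z)\ge d(x,q)+d(q,z)-\kappa\qquad\text{for }z\in Z_{j-1},\tag{3.2}$$
$$d(x,x')\ge d(x,q)+d(q,q')+d(q',x')-\kappa\qquad\text{if }d(q,q')\ge\kappa.$$

These give the claim except when $x\in\sigma_j$ and $x'\in a\sigma_j$, with $a\ne1$ and $d(q_j,aq_j)<\kappa$. In that case, let $y\in\sigma_j$ be at distance $u$ from $q_j$. Then $d(y,C_Y)\ge u$, so (2.2) gives $d(y,ay)\ge2u-c_0$. The segments $\sigma_j$ and $a\sigma_j$ therefore fellow travel for only a uniformly bounded time, which completes the induction.

*Step 2: a competing realization.* Replace each cluster, together with the segments $[f(h),p(h)]$ leaving it, by $Y'$. Here $C_Y$ is regarded as a single vertex with stabilizer $A_Y$. Then prune trivial vertices of valence one, and erase trivial vertices of valence two. This gives a new realization of an $\mathcal A$-tree.

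We show that, for large $k$, the element $w$ is $K_0$-straight in it, with $K_0$ depending only on $n$. We may assume that $w$ acts hyperbolically. Its axis then crosses long edges.

The endpoints of these edges lie within $K'$ of the axis of $\rho(w)$, and the coordinate $t_i$ never decreases by more than $K'$. So the points $p(h)$ met along the axis are within $o(1)$ of the axis of $\rho(w)$. They occur in increasing order, with gaps tending to infinity.

In the new tree, two consecutive such points are joined either by a geodesic segment or by a path in some $Y'$. By (3.1), this path is a $(1,c_1)$-quasi-geodesic, and its number of vertices is bounded in terms of $n$. The Morse lemma gives $K_0$. Erasing vertices only passes to a subsequence of half-edges.

*Step 3: using minimality.* Each $\sigma_j$ replaces a segment of length $R$, and $|\sigma_j|\le d(p(h_j),C_Y)\le R+O(1)$. By Step 2, the new realization is shorter than the old one by at most $1$. Therefore
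$$|\sigma_j|=R+O(1)\qquad\text{for every }j.$$

The point $f(h_j)$ is within $O(1)$ of $Z_{j-1}$, and at distance $R$ from $p(h_j)$. So (3.2) gives $d(q_j,f(h_j))=O(1)$. In particular, every foot is within $O(1)$ of $C_Y$.

On the other hand, the point of $\sigma_i$ at distance $u$ from $q_i$ is at distance at least $u$ from $C_Y$. Hence later segments are attached to $\sigma_i$ only within $O(1)$ of its foot. Together with (3.1), this gives
$$d(p(h),p(h'))\ge2R+d(f(h),f(h'))-O(1)\tag{3.3}$$
for any two distinct long half-edges $h,h'$ at the same cluster.

To a reduced path in the original tree, associate the broken geodesic that follows its long edges and crosses each cluster along $[f(h),f(h')]$. By (3.3), this is an $R$-local $(1,O(1))$-quasi-geodesic. For large $k$, all these broken geodesics are therefore uniform quasi-geodesics.

Fix such a $k$. Each $A_Y$ acts properly and cocompactly on $C_Y$. So the length of the broken geodesic from $f(h)$ to $gf(h)$ is bounded below by an increasing affine function of the word length of $g$. The orbit map is then a quasi-isometric embedding, and $\rho$ is Schottky. This is a contradiction. ∎

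### 3.3. Chains

**Corollary 3.3.** *Let $\rho\in\mathcal T_\eta$ be non-Schottky, and let $w$ be $K$-straight in a realization of an $\mathcal A$-tree. There are $D$ and $K'$, depending only on $n,\eta,K$, such that $F$ is obtained from $\mathcal A$ by at most $2n$ steps of the following types:*

- *(a) add a cyclic factor $\langle a\rangle$ with $\ell(a)\le D$;*
- *(b) replace two factors by $A*A'$, where $A,A'$ are suitable representatives and $d(C(A),C(A'))\le D$;*
- *(c) replace a factor $A$ by $A*\langle t\rangle$, where $d(C(A),tC(A))\le D$.*

*Moreover, the last step comes from a tree with one orbit of edges. This tree has a realization of length at most $D$ in which $w$ is $K'$-straight.*

*Proof.* Apply Proposition 3.2, and choose a minimal subgraph $J$ of the kind it provides. Then $J$ is a loop with no nontrivial vertex, an arc whose only nontrivial vertices are its endpoints, or a loop with exactly one nontrivial vertex. These cases give (a), (b) and (c) respectively. Let $A''$ be the free factor carried by $J$.

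If $A''\ne F$, collapse $J$. Every half-edge at the collapsed subtree has its image boundedly close to $C(A'')$. In cases (b) and (c), this holds because $C(A)\subset C(A'')$. In case (a), it follows from (2.1) and $\ell(a)\ge\eta$.

Move these images equivariantly into $C(A'')$. This gives a realization for the new system in which $w$ is straight with a controlled constant, and we repeat.

Each step increases $\sum(2\operatorname{rank}A_i-1)$, so $A''=F$ after at most $2n$ steps. At that point $J$ is the whole quotient graph. Since trivial vertices have valence at least three, it is a single edge. ∎

## 4. The strong $Q$-conditions imply primitive stability

**Proposition 4.1.** *If $\rho\in\mathcal T_\eta$ satisfies the strong $Q$-conditions, then it is primitive stable.*

*Proof.* We may assume that $\rho$ is not Schottky. In this proof, "bounded" means bounded independently of the primitive element $w$.

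We begin with an observation. Fix $L$, and consider tuples $(y_1,\dots,y_r)$ that extend to a basis of $F$ and move some common point of $\mathbb H^3$ by at most $L$. *There are finitely many such tuples up to conjugacy.*

Indeed, the $y_i$ and the $y_iy_j$, for $i\ne j$, are primitive of length at most $2L$. By the strong $Q$-conditions, their cyclically reduced lengths are bounded. Their axes in the Cayley tree are then pairwise boundedly close, so some vertex of the tree is moved a bounded distance by every $y_i$. This argument appears in [Min13, §3].

Now let $w$ be primitive. Realize the Cayley tree of a basis containing $w$ by sending the identity to a point on the axis of $\rho(w)$. Since $\ell(w)\ge\eta$, the element $w$ is straight with a constant depending only on $\eta$. Apply Corollary 3.3, starting from the empty system.

We claim that every factor created in this process has a basis that moves some point a bounded distance. This is clear for a step of type (a).

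Suppose the claim holds for the factors created so far. By the observation, these factors belong to a finite list up to conjugacy, independently of $w$. So each $C(A)/A$ has bounded diameter, and every point of $C(A)$ is moved a bounded distance by some conjugate of the chosen basis of $A$. The claim follows for a step of type (b). It also follows for type (c), after multiplying $t$ on the right by a suitable element of $A$.

Let $e$ be the edge of the last step, and let $x$ be the image of one of its half-edges. We have obtained a basis of $F$ that moves $x$ a bounded distance. It consists of bases of the vertex groups, together with the letter $t$ in case (c).

After conjugating $w$, this basis belongs to a finite list. The point $x$ then lies in a bounded set, because two elements of the basis generate a non-elementary group. So it suffices to find uniform quasi-geodesic constants for this basis and the base point $x$.

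If $w$ fixes a vertex, it is conjugate into one of finitely many Schottky groups, and we are done. Otherwise, let $(g_ie)_{i\in\mathbb Z}$ be the successive edges on its axis. Each $g_i^{-1}g_{i+1}$ lies in a vertex group, up to multiplication on either side by $t^{\pm1}$. The vertex groups are convex cocompact. So the orbit map sends the Cayley geodesic from $g_i$ to $g_{i+1}$ to a uniform quasi-geodesic.

By straightness, the points $g_ix$ lie boundedly close to the axis of $\rho(w)$. Their coordinates $\tau_i$ along this axis satisfy $\tau_j-\tau_i\ge(j-i)/K''-K''$ for $i\le j$, with $K''$ bounded. Hence, for a bounded $C$,
$$\sum_{i\le k<j}|g_k^{-1}g_{k+1}|\le C(\tau_j-\tau_i)+C.$$

The concatenation of the Cayley geodesics $[g_i,g_{i+1}]$ is thus a $w$-periodic path whose image is a uniform quasi-geodesic. Any $w$-periodic path in the Cayley tree contains the axis of $w$. So any two vertices $u,u'$ of that axis satisfy $|u^{-1}u'|\le C'd(ux,u'x)+C'$, with $C'$ bounded. ∎

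## 5. A set of finite volume

Fix $\eta$ and $L$. Let $\rho\in\mathcal T_\eta$ be non-Schottky, and let $w$ be primitive with $\ell(w)\le L$. Apply Corollary 3.3 to the system $\{\langle w\rangle\}$. The straightness condition is empty in this case.

We call the proper free factors that occur in this process *chain factors*. All constants in this section depend only on $n,\eta,L$. In particular, a cyclic chain factor has a generator of length at most $L'=\max(L,D)$.

### 5.1. The boundary of a chain factor

A *neck of length $N$* for a non-cyclic Schottky group is a pair of half-spaces at distance $N$ from each other, whose closed ideal discs together cover the limit set and both meet it.

**Lemma 5.1.** *The necks of non-cyclic chain factors have bounded length.*

*Proof.* Let $A''$ be created by a step of type (b) or (c). Let $\sigma$ be a segment of length at most $D+2c$ joining $H(A)$ to $H(A')$, where $A'=tAt^{-1}$ in case (c). The set
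$$W=A''\cdot\big(H(A)\cup\sigma\cup H(A')\big)$$
is connected, lies in $H(A'')$, and accumulates on all of $\Lambda(A'')$.

Let $P,P'$ be a neck of $A''$ of large length $N$, and let $z$ be the midpoint of their common perpendicular. The set $W$ must meet the plane bisecting this perpendicular, and $H(A'')$ meets this plane only within distance $1$ of $z$.

So some translate of $H(A)$ or $H(A')$ passes within $D+2c+1$ of $z$. If $N/2>D+2c+1$, this translate is contained in neither $P$ nor $P'$. The limit set of the corresponding conjugate subgroup therefore meets both discs.

If that subgroup is non-cyclic, then $P,P'$ is also a neck for it, and we conclude by induction on the number of steps.

Otherwise it is generated by an element $a$ with $\ell(a)\le L'$, having one fixed point in each disc. Take a point of $\Lambda(A'')$ not fixed by $a$. Two consecutive points of its $\langle a\rangle$-orbit lie in different discs. Their projections to the axis of $a$ are $\ell(a)$ apart, and they lie within a universal distance of $P$ and $P'$ respectively. This bounds $N$. ∎

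**Lemma 5.2.** *There is $\Delta$ such that $\partial C(A)/A$ has diameter at most $\Delta$ in $\mathbb H^3/A$, for every chain factor $A$.*

*Proof.* For cyclic $A$ this is clear. Let $A$ have rank $r\ge2$, and give $\Omega(A)$ its Poincaré metric. The surface $\Omega(A)/A$ has area $4\pi(r-1)$.

Fix $x\in\partial C(A)$, and use the visual metric from $x$. Since $d(x,H(A))=c$, the set $\Lambda(A)$ has two points at a definite distance from each other. It also has a third point at a definite distance from both, as otherwise $A$ would have a long neck.

Compare $\Omega(A)$ with the sphere punctured at these three points. By the Schwarz lemma and compactness, the Poincaré metric of $\Omega(A)$ is at least a definite multiple of the visual metric.

Let $D_x$ be the visual disc of radius $\pi/4$ centered at the endpoint of the outward normal at $x$. It lies in $\Omega(A)$, and its Poincaré area is at least some constant $a_0>0$.

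For $\xi\in D_x$, consider the nearest point projection of $\xi$ to $C(A)$. It lies in the horoball centered at $\xi$ through $x$, and behind the support plane at $x$. It is therefore within a universal distance of $x$.

Every $A$-orbit in $\partial C(A)$ is $1$-separated. Choose a maximal $A$-invariant $1$-separated subset $S\subset\partial C(A)$. By the previous paragraph, each point of $\Omega(A)$ lies in at most $M_0$ of the discs $D_x$ with $x\in S$, where $M_0$ is universal. Thus
$$|S/A|\le\frac{4\pi(r-1)M_0}{a_0}.$$
So the connected set $\partial C(A)/A$ is covered by a bounded number of unit balls. ∎

The hulls in steps (b) and (c) may overlap deeply. To use Lemma 5.2, we need their boundaries to be close.

Call $\rho$ *generic* if neither of $\Lambda(A),\Lambda(A')$ contains the other, for all pairs of the following two forms:

- $A$ and $A'$, where $A*A'$ is a free factor of $F$, possibly $F$ itself;
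- $A$ and $A'=tAt^{-1}$, where $A*\langle t\rangle$ is a free factor of $F$, possibly $F$ itself.

Almost every $\rho\in\mathcal T_\eta$ is generic. Indeed, there are countably many such pairs, and Schottky limit sets have zero area. It then suffices to apply Fubini's theorem, varying $\rho(t)$ in the second case and conjugating $\rho|_{A'}$ in the first.

**Lemma 5.3.** *If $\rho$ is generic, then $d(\partial C(A),\partial C(A'))=d(C(A),C(A'))$ for all these pairs.*

*Proof.* This is clear if $C(A)$ and $C(A')$ are disjoint. Suppose that they meet while their boundaries do not.

The connected set $\partial C(A)$ accumulates at a point outside $\Lambda(A')$, so it has points outside $C(A')$. It is therefore disjoint from $C(A')$. Likewise $\partial C(A')$ is disjoint from $C(A)$. Then $C(A)\cap C(A')$ is a nonempty proper subset of $\mathbb H^3$ that is both open and closed, which is absurd. ∎

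### 5.2. The volume estimate

**Proposition 5.4.** *For all $\eta$ and $L$, there is a Borel set $B\subset X_n$ of finite measure with the following property. Let $\rho\in\mathcal T_\eta$ be generic and non-Schottky, and let $w$ be primitive with $\ell(w)\le L$. Then $F$ has a basis $(y_1,\dots,y_n)$, containing a conjugate of $w$, such that*
$$[\rho(y_1),\dots,\rho(y_n)]\in B.$$

*Proof.* Fix $o\in\mathbb H^3$. The convex hull of the limit set varies continuously with a Schottky representation. We can therefore choose the sections $s$ so that, for each Schottky character $\alpha$, the point $o$ is within $1$ of the boundary of the set $C$ associated with $s(\alpha)$.

Let $\mathcal K$ be the compact set of $g\in G$ such that
$$d(o,go)\le 3L'+4c+2D+2\Delta+2.$$
Let $B_2$ be the set of points of $X_2$ represented in $\mathcal K^2$. Write $B_r^*$ for the set of Schottky characters in $B_r$. For $3\le r\le n$, let $B_r$ be the union of the sets
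$$\{[s(\alpha),t]:\ \alpha\in B^*_{r-1},\ t\in\mathcal K\},$$
$$\{[s(\alpha),g\,s(\beta)g^{-1}]:\ \alpha\in B^*_{r'},\ \beta\in B^*_{r''},\ g\in\mathcal K\}\qquad(r'+r''=r,\ \ r',r''\ge2).$$
By (M1)–(M3), each $B_r$ has finite measure.

We show by induction on $r$ that every group of rank $r\ge2$ created in the chain, including $F$, has a basis whose character lies in $B_r$. This basis will contain conjugates of the bases used before, and hence a conjugate of $w$ whenever the group contains one. Then $B=B_n$ is the required set.

Suppose that a chain factor $A$ has a basis with image $g\,s(\alpha)g^{-1}$, where $\alpha\in B_r^*$. Conjugating the basis by $a\in A$ replaces $g$ by $\rho(a)g$. By Lemma 5.2, we can thus arrange that $go$ is within $\Delta+1$ of any prescribed point of $\partial C(A)$. We now go through the possible steps.

*Type (c), with $A$ non-cyclic.* By Lemma 5.3, there are $x,y\in\partial C(A)$ with $d(x,ty)\le D$. Arrange that $go$ is within $\Delta+1$ of $x$. Choose $a\in A$ such that $ago$ is within $\Delta+1$ of $y$. Then $g^{-1}\rho(ta)g\in\mathcal K$, and we add $ta$ to the basis.

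*Type (b), with both factors non-cyclic.* By Lemma 5.3, there are $x\in\partial C(A)$ and $x'\in\partial C(A')$ with $d(x,x')\le D$. Arrange that $go$ is near $x$ and that $g'o$ is near $x'$, where $g'$ plays the role of $g$ for $A'$. Then $g^{-1}g'\in\mathcal K$, and we take the union of the two bases.

*Type (b), with only $A'=\langle a\rangle$ cyclic.* Choose $x,x'$ and $g$ as in the previous case. The element $a$ moves $x'$ by at most $L'+2c$. So $g^{-1}\rho(a)g\in\mathcal K$, and we add $a$ to the basis.

*Rank two.* The new group is either $\langle a\rangle*\langle a'\rangle$, with axes at distance at most $D+2c$, or $\langle a\rangle*\langle t\rangle$. In the second case, multiply $t$ on the right by a suitable power of $a$. In both cases, the two generators move a common point by at most $L'+4c+2D$. The character therefore lies in $B_2$. ∎

### 5.3. End of the proof

*Proof of Theorem 1.5.* Let $\eta^{-1}$ and $L$ range over the positive integers, and apply Lemma 2.4 to each of the sets given by Proposition 5.4. Discard the resulting null sets, together with the non-generic representations.

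Let $\rho\in\mathcal T_\eta$ be a remaining representation that is not recurrent. If $\rho$ is Schottky, it is primitive stable.

Otherwise, fix $L$. Only finitely many conjugacy classes of bases of $F$ have their character in the corresponding set $B$. By Proposition 5.4, every primitive $w$ with $\ell(w)\le L$ is conjugate to a member of one of these bases. So $\rho$ satisfies the strong $Q$-conditions, and Proposition 4.1 shows that it is primitive stable. ∎

*Proof of Theorem 1.2.* The implication (1)⇒(2) follows from Minsky's theorem and Lemma 2.2. The implication (2)⇒(3) follows from $|\lambda|^2\ge\ell^2$.

Assume (3), and let $U$ be the neighborhood given by Lemma 2.1. Every point of $U$ is thick, non-recurrent, and Schottky on proper free factors. By Theorem 1.5, some point of $U$ is primitive stable, so it satisfies the strong $Q$-conditions. By Lemma 2.1, $\rho$ satisfies them too. Proposition 4.1 now gives (1). ∎

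*Proof of Corollary 1.3.* If a wandering character is a limit of primitive stable ones, then it is thick by Lemmas 2.1 and 2.2. By Theorem 1.2 it is primitive stable. Since primitive stability is an open condition, it is not a boundary point. ∎

*Proof of Corollary 1.4.* The loxodromic elements of a geometrically finite group have lengths bounded away from zero. If $[\rho]$ is wandering, its nontrivial separable elements are loxodromic by Lemma 2.1. So condition (2) of Theorem 1.2 holds. The converse is Minsky's theorem. ∎

## 6. Rank two in all dimensions

Let $G=\mathrm{Isom}(\mathbb H^d)$. We use the following theorem of Schlich [Sch22, Sch25]: *there is $L_0$ such that every representation $F_2\to G$ satisfying the $Q_{L_0}$-conditions is primitive stable.* The connectedness argument below is the coarse form of Bowditch's [Bow98]; compare [Sch25].

*Proof of Theorem 1.6.* For almost every $\rho$, no primitive element is parabolic.

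Suppose that $(a,b)$ is a basis and $\rho(a)$ is elliptic or trivial. Then $\rho(a)^{m_j}\to1$ for some $m_j\to\infty$, and the automorphisms $b\mapsto ba^{m_j}$ show that $[\rho]$ is recurrent.

We may therefore assume that all primitive elements are loxodromic and that $\rho$ is not primitive stable. By Schlich's theorem, infinitely many primitive conjugacy classes have length at most $L_0$.

*Step 1: an inequality.* There is a universal constant $C$ such that, if $\ell(a),\ell(b)\ge C$, then
$$\max\{\ell(ab),\ell(ab^{-1})\}\ge\ell(a)+\ell(b)-C.\tag{6.1}$$

If the two axes are at distance at least $1$, this follows by considering the broken geodesic formed by the axes and their common perpendicular.

Otherwise, look from a point $x$ within $1$ of both axes. The pairs $(a^+,a^-)$ and $(b^+,b^-)$ have definite visual size. After possibly inverting $b$, it follows that $(a^-,b^+)$ and $(b^-,a^+)$ also have definite visual size. The broken geodesic through $x,ax,abx,abax,\dots$ then has long sides and angles bounded away from zero. This gives (6.1).

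*Step 2: short vertices are connected.* Identify primitive elements, up to conjugacy and inversion, with the vertices of the Farey graph. Fix $L\ge\max(L_0,2C)$. Call a vertex *short* if its length is at most $L$, and *long* otherwise.

Suppose that the short vertices span a disconnected subgraph. Choose short vertices $u,u'$ in different components, separated by as few Farey edges $e_1,\dots,e_m$ as possible. By minimality, all endpoints of the $e_i$ are long.

By (6.1), one of the two triangles adjacent to $e_i$ has its third vertex strictly longer than both ends of $e_i$. Assign such a triangle to $e_i$. It does not contain $u$ or $u'$, so it is one of the $m-1$ triangles lying between consecutive edges $e_j,e_{j+1}$.

Some triangle is then assigned to two of its sides. It has two different strictly longest vertices, which is absurd.

The short vertices thus span an infinite connected graph. Hence there are infinitely many conjugacy classes of bases $(a,b)$ with $\ell(a),\ell(b)\le L$.

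*Step 3: these bases are bounded.* The sets $M_a=\{x:d(x,ax)\le L+1\}$ and $M_b$ are convex and nonempty. As in (2.2), we have $d(x,a^{\pm1}x)\ge2d(x,M_a)-c_0$, and likewise for $b$.

Suppose that $\delta=d(M_a,M_b)$ is large, and let $z$ be the midpoint of the shortest segment between these sets. The segments $[z,a^{\pm1}z]$ and $[z,b^{\pm1}z]$ have length at least $\delta-c_0$. The first two leave $z$ almost towards $M_a$, and the other two almost towards $M_b$. It follows that $\ell([a,b])\ge4\delta-O(1)$.

By Nielsen's theorem, $\ell([a,b])$ does not depend on the basis. So $\delta$ is bounded in terms of $\rho$, and each of our bases moves some point a distance bounded in terms of $\rho$.

The orbit of $[\rho]$ therefore visits infinitely often one of countably many sets as in (M3). By Lemma 2.4, almost every such $\rho$ is recurrent. ∎

## 7. Further questions

The question left open by Theorem 1.2 is whether every wandering character is thick. Thickness enters the proof through Lemma 2.3. Without it, the sets $C(A)$ must be enlarged to contain Margulis tubes whose boundaries have unbounded diameter, and Lemma 5.2 fails. We do not know how to control the volume contributed by factors attached along such tubes.

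For $n\ge3$ and $d\ge4$, two other ingredients are missing. One is Sullivan's theorem, used in Lemma 2.1. The other is the area of the conformal boundary, used in Lemma 5.2. In rank two, we do not know whether the null set in Theorem 1.6 can be removed when $d\ge4$.

Finally, Theorem 1.5 gives recurrence rather than ergodicity. It would be interesting to know whether the representations that are Schottky on every proper free factor, but not primitive stable, form a null set.

## References

- [BS17] I. Biringer, J. Souto, *Thick hyperbolic 3-manifolds with bounded rank*, arXiv:1708.01774.
- [Bow98] B. Bowditch, *Markoff triples and quasifuchsian groups*, Proc. London Math. Soc. 77 (1998).
- [CS13] R. Canary, P. Storm, *Moduli spaces of hyperbolic 3-manifolds and dynamics on character varieties*, Comment. Math. Helv. 88 (2013).
- [CDP90] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441 (1990).
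- [Flé25] B. Fléchelles, *Primitive stability and the Q-conditions for the rank two free group in hyperbolic d-space*, arXiv:2507.09771.
- [GM13] T. Gelander, Y. Minsky, *The dynamics of Aut(Fₙ) on redundant representations*, Groups Geom. Dyn. 7 (2013).
- [KW04] I. Kapovich, R. Weidmann, *Freely indecomposable groups acting on hyperbolic spaces*, Internat. J. Algebra Comput. 14 (2004).
- [LX20] J. Lee, B. Xu, *Bowditch's Q-conditions and Minsky's primitive stability*, Trans. Amer. Math. Soc. 373 (2020).
- [Lub11] A. Lubotzky, *Dynamics of Aut(Fₙ) actions on group presentations and representations*, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press (2011).
- [Min13] Y. Minsky, *On dynamics of Out(Fₙ) on PSL₂(ℂ) characters*, Israel J. Math. 193 (2013).
- [RR21] J. Rebelo, R. Roeder, *Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlevé 6*, arXiv:2104.09256.
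- [Sch22] S. Schlich, *Equivalence of primitive-stable and Bowditch actions of the free group of rank two on Gromov-hyperbolic spaces*, preprint (2022).
- [Sch25] S. Schlich, *Bowditch representations in Gromov-hyperbolic spaces: characterizations, dynamics of Out(F₂) and recognition*, arXiv:2511.10551.
- [Ser19] C. Series, *Primitive stability and Bowditch's BQ-condition are equivalent*, arXiv:1901.01396.
- [Sou08] J. Souto, *Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3-manifolds*, arXiv:0904.0237.
- [SS06] J. Souto, P. Storm, *Dynamics of the mapping class group action on the variety of PSL₂ℂ characters*, Geom. Topol. 10 (2006).
- [Sul85] D. Sullivan, *Quasiconformal homeomorphisms and dynamics II*, Acta Math. 155 (1985).
- [TWZ08] S. P. Tan, Y. L. Wong, Y. Zhang, *Generalized Markoff maps and McShane's identity*, Adv. Math. 217 (2008).
- [Whi02] M. White, *Injectivity radius and fundamental groups of hyperbolic 3-manifolds*, Comm. Anal. Geom. 10 (2002).
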